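\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbS}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nor}{\trianglelefteq}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Free $p$-group actions on products of spheres]{A Linear Bound for Free $p$-Group Actions on Products of Spheres}
\author{Claude}
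\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are absolute constants $C$ and $p_0$ such that, for every prime $p\geq p_0$, every finite $p$-group of rank $r$ acts freely and smoothly on a product of at most $Cr$ spheres. The action comes from a structure theorem for $p$-groups of rank $r$. For the finitely many smaller primes we reduce the same statement to a question of Pyber.
\end{abstract}

\maketitle

\section{Introduction}

Every finite group $G$ acts freely on some product of spheres, and a long-standing problem is to find how many spheres are needed. The answer is expected to be governed by the rank $\rk(G)$, the largest $r$ such that $G$ contains $(\bbZ/p)^r$ for some prime $p$. The conjecture that at least $\rk(G)$ spheres are necessary was proved by Hanke \cite{hanke} when $p$ is large compared to the dimension, and recently by VandeBogert \cite{vandebogert} for $p=2$.

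This paper is about the existence of actions. Benson and Carlson \cite{benson-carlson} asked whether $\rk(G)$ spheres suffice up to homotopy. For $p$-groups, Yal\c c\i n \cite{yalcin} proposed the following smooth version.

\begin{conjecture}\label{conj:main}
A finite $p$-group of rank $r$ has a free smooth action on a product of $r$ spheres.
\end{conjecture}

The homotopy version was proved for $r=2$ by Adem and Smith \cite{adem-smith}, and for $r=3$ and $p$ odd by Klaus \cite{klaus}. The smooth version is known for $r=2$ \cite{unlu-yalcin1}, for groups of class two \cite{unlu-yalcin2}, and for $r=3$ and $p$ odd \cite{yalcin}. We prove that in all ranks, and at all but finitely many primes, the conjecture is true up to a constant factor.

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $p_0$ with the following property. If $p\geq p_0$ is a prime, then every finite $p$-group of rank $r$ acts freely and smoothly on a product of at most $Cr$ spheres.
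\end{theorem}

The constants are effective but very large, and we do not prove Conjecture~\ref{conj:main} itself.

As in \cite{unlu-yalcin1} and \cite{yalcin}, the action is an iterated sphere bundle built with a theorem of L\"uck and Oliver \cite{lueck-oliver}. We move up a normal series of $G$, using one sphere for a factor of order $p$ and at most $r$ spheres for an abelian factor of any size. The obvious series has on the order of $\log r$ abelian factors, and the difficulty is to find a better one.

Write $\|G\|=\log_p|G|$ and $\|G:H\|=\log_p|G:H|$. Let $s(G)$ be the maximum of $\|H/H'\|$ over all subgroups $H\leq G$. For $0<\theta\leq1$, we call a prime $p$ \emph{$\theta$-good} if $s(G)\geq\theta\|G\|$ for every finite $p$-group $G$. The series we use is given by the following theorem.

\begin{theorem}\label{thm:structure}
Let $p$ be a $\theta$-good prime and $G$ be a finite $p$-group of rank $r$. Let $A$ be maximal among the abelian normal subgroups of $G$ of exponent dividing $p^2$, and let $\overline G=G/C_G(A)$. Then $\overline G$ has a normal subgroup $U$ such that
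$$\|\overline G:U\|+\|U'\|\leq C(\theta)\,r,$$
where $C(\theta)$ depends only on $\theta$. Moreover, $G$ acts freely and smoothly on a product of at most $(C(\theta)+2)r$ spheres.
\end{theorem}

The remaining factor $U/U'$ need not be small: in the examples of Ol'shanskii \cite{olshanskii}, $\|\overline G\|$ grows like $r^2$.

Pyber asked whether there is a single $\theta$ for which all primes are $\theta$-good (\cite{pyber}, Kourovka Notebook, Problem 14.76; see also \cite{sabatini}, \cite{eberhard-sabatini}). We include a proof of the case that we use.

\begin{theorem}\label{thm:good}
There are absolute constants $\theta>0$ and $p_0$ such that every prime $p\geq p_0$ is $\theta$-good.
\end{theorem}

Theorem~\ref{thm:main} follows from these two results. The size of $p$ matters only in Theorem~\ref{thm:good}, so a positive answer to Pyber's question for the primes below $p_0$ gives Theorem~\ref{thm:main} for all primes.

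Section~\ref{sect:bundles} contains the bundle construction. In Section~\ref{sect:laffey} we find large subgroups of small class, and in Section~\ref{sect:filtrations} we attach a canonical filtration to every $p$-group. Theorem~\ref{thm:good} is proved in Section~\ref{sect:good} and Theorem~\ref{thm:structure} in Section~\ref{sect:construction}.

\section{Vector bundles induced from normal subgroups}\label{sect:bundles}

Let $K$ and $\Gamma$ be finite groups, and let $\cH$ be a set of subgroups of $K$ closed under conjugation and passage to subgroups. A collection of homomorphisms $\alpha_H\colon H\to\Gamma$, $H\in\cH$, is \emph{compatible} if, for each conjugation map $c_g\colon H\to H_1$ between members of $\cH$, the maps $\alpha_{H_1}\circ c_g$ and $\alpha_H$ are conjugate in $\Gamma$. We use the L\"uck--Oliver theorem in the following form; see \cite[Theorem 4.3 and the proof of Corollary 4.4]{unlu-yalcin1}.

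\begin{theorem}\label{thm:LO}
Let $M$ be a closed smooth $K$-manifold with isotropy in $\cH$, let $(\alpha_H)$ be compatible, and let $\rho$ be a unitary representation of $\Gamma$. Then there is a smooth $K$-vector bundle over $M$ which is trivial as an ordinary bundle, and whose fiber over each $x$ is a positive multiple of $\rho\circ\alpha_{K_x}$.
\end{theorem}

\begin{proposition}\label{pro:step}
Let $G$ be a finite $p$-group of rank $r$, and let $N\leq K$ be normal subgroups with $K/N$ abelian. Let $M$ be a closed smooth $G$-manifold on which $N$ acts freely. Then $G$ acts smoothly on a product of $M$ and at most $\min(r,\|K/N\|)$ spheres in such a way that $K$ acts freely.
\end{proposition}

\begin{proof}
Freeness is detected on elements of order $p$, so we may assume that $K/N$ is elementary abelian. The groups $K_x$ embed in $K/N$. Hence they are elementary abelian, and their largest rank $j$ is at most $\min(r,\|K/N\|)$. It suffices to show that if $j>0$, then one more sphere lowers $j$.

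Let $E=(\bbZ/p)^j$ and $\Gamma=E\rtimes GL(E)$. For each elementary abelian $H\leq K$ of rank at most $j$, choose an injection $\alpha_H\colon H\to E$. Any two injections differ by an element of $GL(E)$, so these maps are compatible. Let $\rho$ be induced from the reduced regular representation of $E$. Then $\rho^E=0$. Theorem~\ref{thm:LO} gives a $K$-bundle $\xi$ with $(\xi_x)^{K_x}=0$ whenever $\rk(K_x)=j$.

Let $\zeta$ be the direct image of $G\times_K\xi$ under the covering $G\times_KM\to M$. It is a smooth $G$-bundle with fibers
$$\zeta_x=\bigoplus_{gK\in G/K}\xi_{g^{-1}x},$$
and it is trivial as an ordinary bundle. Since $K$ is normal, $K_x$ preserves each summand, and acts on it through the isomorphism $K_x\to K_{g^{-1}x}$ given by conjugation. Thus $(\zeta_x)^{K_x}=0$ whenever $\rk(K_x)=j$. The sphere bundle of $\zeta$ is a smooth $G$-manifold diffeomorphic to $M\times\bbS^n$ for some $n$, and its $K$-isotropy groups have rank less than $j$.
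\end{proof}

\section{A generalization of Laffey's theorem}\label{sect:laffey}

From now on all groups are finite $p$-groups. We write $\gamma_i(X)$ for the lower central series, $X^m$ for the subgroup generated by the $m$-th powers, and $[Y,{}_kX]$ for $[Y,X,\dots,X]$ with $k$ copies of $X$. For normal subgroups $X$ and $Y$, Hall's collection formula gives
\begin{equation}\label{eq:hall}
[X^{p^k},Y]\equiv[X,Y]^{p^k}\quad\text{modulo}\quad\prod_{t=1}^k[Y,{}_{p^t}X]^{p^{k-t}};
\end{equation}
see \cite[Theorem 2.4]{FGJ}. The argument in the next lemma goes back to Thompson and Laffey \cite{laffey}, and it was developed for verbal subgroups by Gonz\'alez-S\'anchez and Klopsch \cite{GK}. We need a version that produces normal subgroups and controls exponents at every prime.

\begin{lemma}\label{lem:laffey}
Fix $c\geq1$ and $q\in\{0,p^2\}$. With the convention $0^0=1$, put
$$P(X)=\prod_{i=1}^{c+1}\gamma_i(X)^{q^{c+1-i}},\qquad Q(X)=\prod_{i=1}^{c+1}\gamma_{i+1}(X)^{q^{c+1-i}}.$$
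Every $K\nor G$ contains a subgroup $N\nor G$ with $Q(N)=1$ and $|N:P(N)|\geq|K:P(K)|$.
\end{lemma}

\begin{proof}
Choose $N\nor G$ minimal in $K$ subject to the inequality, and suppose that $Q=Q(N)\neq1$. Let $M\nor G$ have index $p$ in $Q$, so that $Q^p[Q,G]\leq M$. We claim that if $X\leq\gamma_i(N)$ and $Y\leq N$ are normal in $G$, where $i\leq c+1$, then
\begin{equation}\label{eq:powers}
[X^{q^{c+1-i}},Y]\equiv[X,Y]^{q^{c+1-i}}\pmod M.
\end{equation}
This is trivial for $q=0$. For $q=p^2$ we apply \eqref{eq:hall} with $k=2(c+1-i)$. The $t$-th error term lies in $\gamma_{j+1}(N)^{p^{k-t}}$, where $j=ip^t\geq i+t$. If $j>c+1$, this group lies in $[Q,N]$. Otherwise $k-t>2(c+1-j)$, and it lies in $Q^p$. This proves the claim.

By \eqref{eq:powers} we have $[P(N),N]M=Q$. So commutation is a nontrivial bilinear pairing $N\times P(N)\to Q/M$. Its kernels $N_1<N$ and $Z<P(N)$ are normal in $G$, and $|N:N_1|=|P(N):Z|$. The three subgroups lemma gives
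$$[\gamma_i(N_1),N]\leq[N,{}_iN_1]\leq[\gamma_i(N),N_1].$$
Using \eqref{eq:powers} twice, we get $[P(N_1),N]\leq[P(N),N_1]M=M$. Hence $P(N_1)\leq Z$ and $|N_1:P(N_1)|\geq|N:P(N)|$. This contradicts the choice of $N$.
\end{proof}

The case $q=0$ reads as follows.

\begin{corollary}\label{cor:laffey}
Let $c\geq1$. Every $K\nor G$ contains a subgroup $N\nor G$ of class at most $c+1$ with $|N:\gamma_{c+1}(N)|\geq|K:\gamma_{c+1}(K)|$. In particular, $|K:N|\leq|\gamma_{c+1}(K)|$.
\end{corollary}

If $Y$ acts on an abelian group $W$, the \emph{length} of $Y$ on $W$ is the least $k$ with $[W,{}_kY]=0$.

\begin{lemma}\label{lem:length}
Let $G$ act on an abelian $p$-group $W$, and let $Y\nor G$.
\begin{enumerate}
\item If $Y$ has class at most two and $L\geq48$, then $Y$ contains a subgroup $Y_1\nor G$ of length at most $L$ on $W$ with $\|Y:Y_1\|\leq192\|W\|/L$.
\item If $Y$ has derived length at most $d$ and $\varepsilon>0$, then $Y$ contains a subgroup $Y_1\nor G$ of length at most $k(d,\varepsilon)$ on $W$ with $\|Y:Y_1\|\leq\varepsilon\|W\|$. Here $k(d,\varepsilon)$ depends only on $d$ and $\varepsilon$.
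\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $Y$ has length $k>L$. Let $I$ be the augmentation ideal of $\bbZ Y$, and put $W_i=I^iW$. By averaging, there is an $i$ with $0\leq i\leq k/2$ such that $D=W_i/W_{i+12}$ satisfies $\|D\|\leq24\|W\|/k$.

Since $\gamma_3(D\rtimes Y)\leq D$, Corollary~\ref{cor:laffey} gives a subgroup $N\nor D\rtimes G$ of class at most three and of index at most $|D|$ in $D\rtimes Y$. As $[D,N]\leq N$, the image $X$ of $N$ in $Y$ has length at most four on $D$. So $J^4W_i\subseteq W_{i+12}$, where $J$ is the ideal of $\bbZ Y$ generated by the elements $x-1$ with $x\in X$.

For $x\in X$ and $y\in Y$ we have
$$(x-1)(y-1)=(y-1)(x-1)+yx([x,y]-1),$$
and $[x,y]\in X\cap Z(Y)$. By induction on $j$ this gives $JI^j\subseteq I^{j-1}J$. Hence, for $j\geq4$,
$$J^4W_{i+j}\subseteq I^{j-4}J^4W_i\subseteq W_{i+j+8}.$$
The length of $X$ on $W$ is therefore at most
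$$i+4+4\lceil(k-i-4)/8\rceil\leq 3k/4+6\leq7k/8,$$
while $\|Y:X\|\leq24\|W\|/k$. We repeat this step until the length is at most $L$. The sum of the numbers $1/k$ that occur is at most $8/L$, which proves (1).

(2) We use induction on $d$, the case $d=0$ being trivial. Choose $X\nor G$ in $Y'$ of length at most $k(d-1,\varepsilon/2)$ with $\|Y':X\|\leq\varepsilon\|W\|/2$. The group $G/X$ acts on
$$\widetilde W=\bigoplus_{j\geq 0}[W,{}_jX]/[W,{}_{j+1}X],$$
which has the same order as $W$. By Corollary~\ref{cor:laffey}, $Y/X$ contains a normal subgroup of $G/X$ of class at most two and index at most $|Y':X|$. Apply (1) to this subgroup and $\widetilde W$, with $L=\max(48,384/\varepsilon)$. The preimage $Y_1$ of the resulting group has the required index, and its length on $W$ is at most $L\,k(d-1,\varepsilon/2)$.
\end{proof}

\section{Optimal filtrations}\label{sect:filtrations}

The construction in this section is modelled on Kempf's optimal one-parameter subgroups \cite{kempf} and on their use for nilpotent Lie algebras in the theory of nilsolitons \cite{lauret}.

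\begin{definition}
A \emph{filtration} of $G$ is a decreasing, left continuous family of normal subgroups $(G_a)_{a\geq0}$ with $G_0=G$, $G_a=1$ for large $a$, and $[G_a,G_b]\leq G_{a+b}$. Its \emph{weights} $e_1,\dots,e_{\|G\|}$ are defined by $\|G_a\|=\#\{i: e_i\geq a\}$. Its \emph{value} is $\sum_i\psi(e_i)$, where
$$\psi(e)=2e-e^2=1-(1-e)^2.$$
Let $v(G)$ be the supremum of the values of all filtrations, and $v_2(G)$ the supremum over those with all weights at most $2$.

A \emph{real filtration} of a finite dimensional Lie algebra over a finite field is defined in the same way, using subspaces indexed by all $a\in\bbR$ and counting dimensions. Its weights may be negative, and its terms need not be ideals.
\end{definition}

\begin{lemma}\label{lem:unique}
Each of $v(G)$ and $v_2(G)$ is attained by a unique filtration. Likewise, a Lie algebra over a finite field has a unique real filtration of largest value. If $H\leq G$, then $v(H)\leq v(G)$ and $v_2(H)\leq v_2(G)$.
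\end{lemma}

\begin{proof}
There are finitely many chief series, and the weights of the filtrations refined by a given one form a closed polyhedron. So the suprema are attained.

Let $(G_a)$ and $(\widetilde G_a)$ be two maximizers. Two chains in a modular lattice generate a distributive lattice. We can therefore number the weights so that $G_a\mapsto\{i:e_i\geq a\}$ and $\widetilde G_b\mapsto\{i:\tilde e_i\geq b\}$ extend to a lattice embedding which takes $\|\cdot\|$ to cardinality. The subgroups
$$M_t=\prod_{a+b=2t}(G_a\cap\widetilde G_b)$$
form a filtration, and its weights are $(e_i+\tilde e_i)/2$. Since $\psi$ is strictly concave, $e_i=\tilde e_i$ for all $i$, and the two filtrations coincide. The same proof applies to real filtrations, with sums of subspaces in place of products.

For the last statement we may assume $H\nor G$, because every subgroup is subnormal. By uniqueness, the terms of an optimal filtration of $H$ are characteristic in $H$, hence normal in $G$. Replacing $H_0$ by $G$ gives a filtration of $G$ with the same value.
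\end{proof}

\begin{lemma}\label{lem:compare}
We have $s(G)\leq v_2(G)\leq v(G)\leq16s(G)$, and $G$ has a normal subgroup $N$ of class at most two with $\|N\|\geq v(G)/16$. The weights of the filtration attaining $v(G)$ satisfy $\sum e_i=\sum e_i^2=v(G)$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:laffey} there is a subgroup $H$ of class at most two with $\|H/H'\|=s(G)$. Giving weight $1$ to $H/H'$ and weight $2$ to $H'$ shows that $s(G)\leq v_2(H)\leq v_2(G)$.

Multiplying all weights by $t>0$ gives another filtration. Differentiating the value at $t=1$ gives $\sum e_i=\sum e_i^2=v(G)$.

Each $G_t/G_{2t}$ is abelian. Hence the weights below $1/8$ have sum at most $s(G)/4\leq v(G)/4$. The weights which are at least $4$ have sum at most $\sum e_i^2/4=v(G)/4$. So the weights in $[1/8,4)$ have sum at least $v(G)/2$. It follows that $\|G_t/G_{2t}\|\geq v(G)/16$ for some $t\in\{\frac18,\frac14,\frac12,1,2\}$. Thus $s(G)\geq v(G)/16$, and Corollary~\ref{cor:laffey} applied to $G_t$ gives $N$.
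\end{proof}

\section{Abelian sections for large primes}\label{sect:good}

In this section we prove Theorem~\ref{thm:good}. The Lazard correspondence identifies $p$-groups of class less than $p$ with Lie rings of $p$-power order and class less than $p$. It matches subgroups with subrings, normal subgroups with ideals, and commutators of normal subgroups with brackets of ideals \cite[Chapter 10]{khukhro}. We use it to apply the previous two sections to such Lie rings.

The idea is that if most weights of an optimal filtration are close to zero, then some of them can be raised at almost no cost. To do this we use the monodromy filtration of a nilpotent operator \cite[1.6]{deligne}. Given a real filtration, write $\deg M$ for the sum of the weights of the filtration induced on a subspace $M$. Comparing intersections with each term shows that
\begin{equation}\label{eq:super}
\deg M_1+\deg M_2\leq\deg(M_1\cap M_2)+\deg(M_1+M_2).
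\end{equation}

\begin{lemma}\label{lem:monodromy}
Let $N$ and $S$ be finite dimensional Lie algebras over $\bbF_p$. Suppose that $S$ has class at most two and acts on $N$ by derivations, that every product of $L$ elements of $S$ acts as zero, and that $p\geq2L$. After a finite extension of scalars, $N$ has a real filtration $(F_a)$ such that
\begin{enumerate}
\item all weights lie in $[-3L^2,3L^2]$, and $S\cdot F_a\subseteq F_{a+1}$;
\item $\deg N=0$, and $\deg M\geq0$ for every $S$-submodule $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a nilpotent operator $b$ put
$$W_k(b)=\sum_{2a-m\geq k}b^a(\ker b^{m+1}),$$
where $a,m\geq0$. This filtration gives the weights $-m,-m+2,\dots,m$ to the successive basis vectors of a Jordan block of size $m+1$. Linear maps that intertwine nilpotent operators preserve these filtrations. The maps $b^k\colon\gr_{-k}\to\gr_k$ are bijective. Hence the whole space has degree zero, and every $b$-stable subspace has nonnegative degree.

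Let $b$ be a derivation of $N$ with $b^L=0$. Since $p\geq2L$, the Clebsch--Gordan formula for $\mathfrak{sl}_2$ holds for the tensor products of its Jordan blocks. So $W(b\otimes1+1\otimes b)$ is the tensor product filtration on $N\otimes N$. The bracket intertwines this operator with $b$, and therefore $[W_k(b),W_l(b)]\subseteq W_{k+l}(b)$.

Next let $\mathfrak a$ be a space of commuting operators in which all products of length $L$ vanish. After a finite extension of scalars, choose $b\in\mathfrak a$ of generic Jordan type. We claim that
\begin{equation}\label{eq:raise}
x\,W_k(b)\subseteq W_{k+1}(b)\quad\text{for all }x\in\mathfrak a.
\end{equation}
Over the algebraic closure, a neighborhood of $b$ in $\mathfrak a$ lies in the conjugacy class of $b$. So $x$ is tangent to that class, that is, $x=by-yb$ for some operator $y$. As $x$ commutes with $b$, we get $b^{m+1}y-yb^{m+1}=(m+1)b^mx$. If $u\in\ker b^{m+1}$ and $m<L$, then
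$$b^m\bigl((m+1)xu-byu\bigr)=0\quad\text{and}\quad b^{m+2}yu=0.$$
Thus $xu\in\ker b^m+b(\ker b^{m+2})\subseteq W_{1-m}(b)$. Applying powers of $b$ gives \eqref{eq:raise}.

Now choose $z\in[S,S]$ generic for the action on $N$. Since $z$ is central in $S$, the algebra $S$ preserves $W(z)$, and it acts on the associated graded Lie algebra $\gr N$ by derivations of degree zero. By \eqref{eq:raise}, these derivations commute. Choose $b\in S$ generic for this action. Refine $W(z)$ by the filtrations $W(b)$ on its graded pieces, and give weight $3Lk+l$ to the piece of bidegree $(k,l)$. Because $|k|,|l|<L$, this is a real filtration of the Lie algebra $N$, and \eqref{eq:raise} gives (1). Finally, $\deg M=3L\deg_{W(z)}M+\deg_{W(b)}\gr M$, which gives (2).
\end{proof}

\begin{proposition}\label{pro:lie}
There are absolute constants $\theta_0>0$ and $p_1$ such that, if $p\geq p_1$, then every finite dimensional Lie algebra $\fg$ over $\bbF_p$ of class less than $p$ satisfies $v(\fg)\geq\theta_0\dim\fg$.
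\end{proposition}

\begin{proof}
For a positive integer $j$ put
$$\tau=2^{-j},\qquad L=2^{14}(j+1),\qquad R=3L^2,\qquad\eta=\frac1{256R^2(j+1)}.$$
Since $1/\eta$ is a polynomial in $j$, we can fix $j$ so that $4\tau<\eta/128$. Then fix $\beta>0$ with $2\beta<\tau$ and $4\beta LR(j+1)\leq1/256$. Let $\theta_0=\beta/4$ and $p_1=2L$.

Let $\fg$ be a counterexample of least dimension $n$. Put $v=v(\fg)$, so that $0<v<\theta_0n$. Let $e_i$ be the weights of the optimal filtration.

\smallskip
\emph{Step 1: We may assume that $\fg$ is graded by the weights $e_i$.}
The associated graded algebra $\gr\fg$ has dimension $n$ and class less than $p$, and its grading defines a filtration of value $v$. We show that no filtration of $\gr\fg$ has larger value. Given one, replace each term by the span of the lowest components of its elements. This makes the terms graded and keeps the weights $f_i$. Choose a homogeneous basis adapted to the new filtration and lift it to $\fg$.

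If a structure constant $c_{ik}^l$ of this basis is nonzero, then either $e_l>e_i+e_k$, or $e_l=e_i+e_k$ and $f_l\geq f_i+f_k$. So for small $t>0$ the weights $(1-t)e_i+tf_i$ define a filtration of $\fg$. Optimality and concavity give $\sum\psi(f_i)\leq v$. We may therefore replace $\fg$ by $\gr\fg$.

From now on subscripts on $\fg$ and on its graded subspaces refer to this grading. By Lemma~\ref{lem:compare}, for $t>0$ we have $\dim\fg_{\geq t}\leq v/t$ and $\dim\fg_{[t,2t)}\leq s(\fg)\leq v$. Hence the ideal $N=\fg_{\geq\tau}$ satisfies
\begin{equation}\label{eq:N}
\dim N\leq(j+1)v,\qquad\sum_{e_i\geq\tau}\psi(e_i)\geq v-2\sum_{e_i<\tau}e_i\geq(1-4\tau)v.
\end{equation}

\smallskip
\emph{Step 2: The subspace $\fg_{\leq2\beta}$ contains a subalgebra of dimension at least $n/2$.}
Write $\la B\ra$ for the subalgebra generated by $B$. Choose a minimal graded subspace $B\subseteq\fg_{\leq\beta}$ with
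\begin{equation}\label{eq:B}
\dim B-\dim\la B\ra_{>\beta}\geq n-2v/\beta.
\end{equation}
This is possible because $\fg_{\leq\beta}$ satisfies \eqref{eq:B}. Note that $\dim B\geq n/2$.

Suppose that $\la B\ra_t\neq0$ for some $t>2\beta$. Let $\lambda$ be a nonzero linear form on $\la B\ra$ supported in degree $t$. The pairing $\lambda([x,y])$ on $B\times\la B\ra_{>\beta}$ is nonzero. Its left kernel $B_1$ is graded, and $\lambda([B_1,\la B\ra])=0$. By the Jacobi identity $[\la B_1\ra,B]\subseteq[B_1,\la B\ra]$, so $\la B_1\ra_{>\beta}$ lies in the right kernel. The two kernels have the same codimension. Hence $B_1$ also satisfies \eqref{eq:B}, a contradiction. Thus $\la B\ra\subseteq\fg_{\leq2\beta}$.

\smallskip
\emph{Step 3: The choice of a small subalgebra.}
Since $\sum e_i=\sum e_i^2>0$, some weight is at least $1$, and so $\la B\ra\neq\fg$. By the minimality of $n$ we have $v(\la B\ra)\geq\theta_0n/2>v/2$. Lemma~\ref{lem:compare} gives a subalgebra $S_0\subseteq\la B\ra$ of class at most two with $\dim S_0\geq v/32$.

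The semidirect product of $S_0$ with the underlying module of $N$ has class less than $p$, so Lemma~\ref{lem:length}(1) applies to this action. Since $192\dim N/L\leq v/64$, we obtain a subalgebra $S\subseteq S_0$ with $\dim S\geq v/64$ such that all products of $L$ elements of $S$ annihilate $N$. As $2\beta<\tau$, the sum $\fh=S\oplus N$ is direct.

\smallskip
\emph{Step 4: A filtration of value greater than $v$.}
Extend scalars to a finite field $\bbF$ over which the filtration $(F_a)$ of Lemma~\ref{lem:monodromy} is defined. Choose a basis of $N$ adapted to both $(N_{\geq a})$ and $(F_a)$, with weights $(e_i,f_i)$. Then $\sum f_i=0$ and $|f_i|\leq R$.

Fix $t>0$, and let $M$ be the $S$-submodule generated by $N_{<t}$. Then $M+N_{\geq t}=N$. Also $M\subseteq N_{<t+2\beta L}$, because $S\subseteq\fg_{\leq2\beta}$. By \eqref{eq:super} and Lemma~\ref{lem:monodromy}(2),
$$\deg N_{\geq t}\leq\deg(M\cap N_{\geq t})\leq R\dim N_{[t,t+2\beta L)}.$$
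Integrating over $t$, we obtain
\begin{equation}\label{eq:corr}
\sum e_if_i=\int_0^\infty\deg N_{\geq t}\,dt\leq2\beta LR\dim N.
\end{equation}

The subspaces $H_t=\sum_{a+\eta b=t}(N_{\geq a}\cap F_b)$ form a real filtration of $N$ with weights $e_i+\eta f_i$, and $[S,H_t]\subseteq H_{t+\eta}$. So we can extend it to a real filtration of $\fh\otimes\bbF$ by giving weight $\eta$ to $S/[S,S]$ and weight $2\eta$ to $[S,S]$. Both $\psi(\eta)$ and $\psi(2\eta)$ are at least $\eta$. By \eqref{eq:N} and \eqref{eq:corr}, the value of this filtration is at least
\begin{align*}
&\eta\dim S+\sum\psi(e_i)+2\eta\sum f_i-2\eta\sum e_if_i-\eta^2\sum f_i^2\\
&\qquad\geq v\Bigl(\frac\eta{64}+1-4\tau-4\eta\beta LR(j+1)-\eta^2R^2(j+1)\Bigr)\\
&\qquad\geq v\Bigl(1-4\tau+\frac\eta{128}\Bigr)>v,
\end{align*}
where the sums run over the basis of $N$.

By Lemma~\ref{lem:unique}, the optimal real filtration of $\fh\otimes\bbF$ is invariant under the Galois group. It therefore comes from a real filtration of $\fh$ of value greater than $v$. Its term of index zero is a subalgebra $\fh^+$, on which it induces a filtration with nonnegative weights. Since $\psi(e)<0$ for $e<0$, we get $v(\fh^+)>v(\fg)$. This contradicts the last statement of Lemma~\ref{lem:unique}.
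\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Assume $p\geq p_1$. First let $K$ be a group of class less than $p$, with Lie ring $\fk$. The subring $\sum_i\{x\in p^i\fk:p^ix=0\}$ is abelian. It meets each cyclic summand of order $p^e$ in a subgroup of order $p^{\lfloor e/2\rfloor}$. Hence $\|p\fk\|\leq2s(K)$. Proposition~\ref{pro:lie} and Lemma~\ref{lem:compare} give $\|\fk/p\fk\|\leq16s(K)/\theta_0$. Therefore
\begin{equation}\label{eq:smallclass}
s(K)\geq\theta_1\|K\|,\qquad\text{where }\theta_1=\theta_0/18.
\end{equation}

Put $d=\lceil128/\theta_1\rceil$ and $\theta=1/(4d)$. Take $p_0$ larger than $p_1$ and $2d\,k(2d,1/2)$. Suppose that $p\geq p_0$, and that $G$ is a $p$-group of least order with $s=s(G)<\theta\|G\|$.

By Lemma~\ref{lem:compare} there are normal subgroups $1=N_0<N_1\leq\dots\leq N_d$ such that $N_{i+1}/N_i$ has class at most two and $\|N_{i+1}/N_i\|\geq s(G/N_i)/16$. We have $\|N_i\|\leq2ds<\|G\|/2$. So by minimality $s(G/N_i)\geq s/2$ for every $i$. Hence $Y=N_d$ has derived length at most $2d$, and $\|Y\|\geq ds/32$.

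Apply Lemma~\ref{lem:length}(2), with $\varepsilon=1/2$, to the action of $Y$ on the direct sum of the factors of its derived series. We obtain a subgroup $K$ with $\|K\|\geq ds/64$ whose class is at most $2d\,k(2d,1/2)<p$. By \eqref{eq:smallclass}, $s\geq s(K)\geq\theta_1ds/64\geq2s$. This is impossible since $s>0$.
\end{proof}

\section{Construction for $p$-groups of arbitrary rank}\label{sect:construction}

We now prove Theorem~\ref{thm:structure}. Let $G$, $r$, $A$ and $\overline G$ be as in its statement, and put $D=C_G(A)$. Then $\|A\|\leq2r$, and $\overline G$ acts faithfully on $A$. By a theorem of Alperin \cite{alperin}, every element of $D$ of order dividing $p^2$ lies in $A$.

The next two results hold for all primes. The first is a weak form of a well-known theorem of Thompson.

\begin{lemma}\label{lem:generators}
Every subgroup $X\leq D$ is generated by at most $3r$ elements.
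\end{lemma}

\begin{proof}
Lemma~\ref{lem:laffey}, applied in $X$ with $c=1$ and $q=p^2$, gives $N\leq X$ of class at most two with $(N')^{p^2}=1$ and $|N:N^{p^2}N'|\geq|X:\Phi(X)|$. The map $x\mapsto x^{p^3}$ is an endomorphism of $N$, so its kernel $N_0$ has order at least $|X:\Phi(X)|$. For $x,y\in N_0$ we have $x^p\in A\leq Z(D)$, and hence $[x,y]^p=1$. So $x\mapsto x^{p^2}$ is a homomorphism on $N_0$. Its kernel lies in $A$ and its image in $\Omega_1(A)$. Thus $\|N_0\|\leq3r$.
\end{proof}

\begin{proposition}\label{pro:almostabelian}
For every $d$ there is a constant $C_d$, depending only on $d$, such that every $Y\leq\overline G$ of derived length at most $d$ satisfies $s(Y)\geq\|Y\|-C_dr$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:length}(2), there is a subgroup $Y_1\leq Y$ with $\|Y:Y_1\|\leq2r$ whose length on $A$ is at most $c=\lceil k(d,1)\rceil$. Define $P$ as in Lemma~\ref{lem:laffey}, with this $c$ and with $q=p^2$. Let $I\subseteq\End(A)$ be the image of the augmentation ideal of $Y_1$. Then $\gamma_i(Y_1)\leq1+I^i$, $(1+I^i)^{p^2}\leq1+I^{i+1}$ and $I^c=0$. Hence $P(Y_1)=1$.

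Let $K\leq G$ be the preimage of $Y_1$, so that $P(K)\leq D$. Lemma~\ref{lem:laffey}, applied in $K$, gives $N\leq K$ of class at most $c+1$ with $(N')^{p^{2c}}=1$ and $|N:P(N)|\geq|Y_1|$. The section $(N\cap D)/P(N)$ of $D$ has class at most $c$ and exponent at most $p^{2c}$. So it has a series with at most $2c^2$ elementary abelian factors, and Lemma~\ref{lem:generators} gives
$$\|ND/D\|\geq\|Y_1\|-6c^2r.$$

Since $G$ has rank $r$, every abelian subgroup of $N'$ has order at most $p^{2cr}$. If $X\leq N$ has class $j\geq3$, then $\gamma_{j-1}(X)$ is such a subgroup. By Corollary~\ref{cor:laffey}, $X$ then has a subgroup of class at most $j-1$ and index at most $p^{2cr}$. Starting from $N$, after at most $c-1$ such steps we reach a subgroup $X$ of class at most two. Its derived subgroup is abelian, so $\|X'\|\leq2cr$. The abelian section $XD/X'D$ of $Y$ therefore satisfies
$$\|XD/X'D\|\geq\|Y\|-(2+8c^2)r.\qedhere$$
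\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $(\overline G_a)$ be the filtration attaining $v_2(\overline G)$, with weights $e_i$, and put
$$\delta=\sum_i(1-e_i)^2=\|\overline G\|-v_2(\overline G).$$
By Lemma~\ref{lem:compare}, $\delta\leq\|\overline G\|-s(\overline G)$. We will bound $\delta$ in terms of itself.

The normal subgroup $N=\overline G_{\theta/4}$ has class at most $8/\theta$, because all weights are at most $2$. The number $m=\|\overline G:N\|$ counts the weights below $\theta/4$, so
$$m\leq\frac{\delta}{(1-\theta/4)^2}\leq\frac\delta{1-\theta/2}.$$
Since $p$ is $\theta$-good, Corollary~\ref{cor:laffey} shows that $\overline G/N$ has a subgroup $Y/N$ of class at most two with $\|Y/N\|\geq\theta m$. The derived length of $Y$ is at most $d=\lceil8/\theta\rceil+2$. Proposition~\ref{pro:almostabelian} now gives
$$\delta\leq\|\overline G\|-s(Y)\leq(1-\theta)m+C_dr\leq(1-\theta/2)\delta+C_dr.$$
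Hence $\delta\leq2C_dr/\theta$.

Let $U=\overline G_{3/4}$. Then $\|\overline G:U\|\leq16\delta$. Since $U'\leq\overline G_{3/2}$, we also have $\|U'\|\leq4\delta$. This proves the first statement, with $C(\theta)=40C_d/\theta$.

To construct the action, we start with a point and apply Proposition~\ref{pro:step} repeatedly. With at most $r$ spheres we make $A$ act freely. Then $D$ acts freely, because all its elements of order $p$ lie in $A$. Next we go through the preimages in $G$ of the series
$$1\leq U'\leq U\leq\overline G,$$
with the first and last steps refined into chief factors of $\overline G$. Each chief factor needs at most one sphere, and the abelian factor $U/U'$ needs at most $r$. The result is a free smooth action of $G$ on a product of at most
$$2r+\|U'\|+\|\overline G:U\|\leq(C(\theta)+2)r$$
spheres.
\end{proof}

Together with Theorem~\ref{thm:good}, this proves Theorem~\ref{thm:main}.

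\end{document}
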